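\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\E}{\mathbb E}
\renewcommand{\Pr}{\mathbb P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\Ent}{\mathcal I}
\newcommand{\KL}{D_{\mathrm{KL}}}
\DeclareMathOperator*{\avg}{avg}
\DeclareMathOperator{\Aut}{Aut}

\title{Lower tails for every subgraph count at every sparse density}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Fix a graph $H$ and $\eta\in[0,1)$, and let $p\to0$. The logarithm of the probability that $G(n,p)$ contains at most $\eta$ times its expected number of copies of $H$ is known to have the order of the smallest expected count among the subgraphs of $H$. We identify the constant as the value of a variational problem, for every $H$ and at every density at which that count diverges. Outside finitely many windows of $p$ the problem is posed over hypergraph kernels. Inside the windows it involves a Bethe-type entropy. We solve the problem exactly for a graph whose symmetry breaking transition is continuous, which cannot happen when $p\gg n^{-1/m_2(H)}$.
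\end{abstract}

\maketitle

\section{Introduction}

Fix a nonempty graph $H$ without isolated vertices, and let $N_H$ count its copies in $G(n,p)$. For $\eta\in[0,1)$ put
\[
 \cL(\eta):=\{N_H\le\eta\,\E N_H\},\qquad D_n(\eta):=-\log\Pr(\cL(\eta)).
\]
The order of $D_n(\eta)$ has been known since the work of Janson, \L uczak, and Ruci\'nski \cite{JLR} and Janson \cite{Janson}. Set
\[
 \mu(J):=n^{v(J)}p^{e(J)},\qquad \Lambda:=\min\{\mu(F):F\subseteq H,\ e(F)\ge1\}.
\]
If $p\to0$ and $\Lambda\to\infty$ then $D_n(\eta)=\Theta(\Lambda)$, while $D_n(\eta)$ is bounded if $\Lambda$ is. The lower tail problem asks for the constant.

The answer depends on which subgraphs attain the order of $\Lambda$, and general formulas are available in three situations. Janson and Warnke \cite{JW} obtained a Poisson rate when there is exactly one such subgraph. Kozma and Samotij \cite{KS} obtained a mean field formula when they are the single edges, that is, when $p\gg n^{-1/m_2(H)}$, where $m_2$ is the $2$-density. Kwan and Pham \cite{KP} and, for $\eta=0$, Jenssen, Perkins, Potukuchi, and Simkin \cite{JPPS3} treated strictly $2$-balanced $H$ at $p=\Theta(n^{-1/m_2(H)})$.

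These results cover all sparse densities when $H$ is strictly $2$-balanced. For other graphs they can miss polynomial ranges of $p$, and they do not cover the windows in which several overlapping subgraphs compete. For example, none applies to two triangles sharing a vertex when $n^{-2/3}\lesssim p\lesssim n^{-1/2}$, or to two triangles sharing an edge when $p\asymp n^{-1/2}$. In this paper we prove one formula that holds in all cases.

\subsection{Results}

Throughout we assume that $p\to0$, that $\Lambda\to\infty$, and that
\[
 c(F):=\lim\mu(F)/\Lambda\in[0,\infty]
\]
exists for every $F\subseteq H$. The last condition can always be arranged by passing to a subsequence.

Call a graph \emph{nontrivial} if it has an edge or, in the case $0<c(K_1)<\infty$, if it has a vertex. A nontrivial $F\subseteq H$ is \emph{leading} if $c(F)<\infty$. The maximal leading subgraphs are the \emph{blocks} of $H$. A \emph{member} is any graph isomorphic to a leading subgraph.

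A member $K$ is a \emph{piece} if it is not the union of two smaller members. The maximal members properly contained in $K$ are its \emph{ports}, and $r(K)$ is their number. A piece without ports is an \emph{atom}. For two triangles sharing an edge at $p\asymp n^{-1/2}$, the edges are atoms, each triangle is a piece with three ports, and $H$ is a member but not a piece.

The variables of our problem record how pieces are attached to one another. A \emph{complex} is a graph built from a member by repeatedly adding a member whose intersection with the current graph is a member. Fix $m$, and think of the vertices of $K_m$ as colors. The \emph{anchor} of a member $C\subseteq K_m$ is its atom with the lexicographically first vertex set. The \emph{skeleton} $T(U)$ of a complex $U\subseteq K_m$ has the pieces of $U$ as its nodes, and joins each piece to the anchors of its ports. It is a tree (Lemma~\ref{lem:tree}).

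Let $R$ be the largest number of pieces in a member. The \emph{type} of a piece $K$ in $U$ is the ball around $K$ in $T(U)$, of radius $R+1$ if $K$ is an atom and $R$ otherwise. Thus a type $\tau$ is a set of subgraphs of $K_m$ with a distinguished root $K_\tau$. The type $a$ of an atom determines the type $\tau$ of each adjacent piece, and we say that $a$ \emph{offers} $\tau$.

For members $C$ and pieces $K$ in $K_m$ put
\[
 \lambda(C):=c(C)m^{-v(C)},\qquad \kappa(K):=\lambda(K)\Big/\prod_{S\text{ port of }K}\lambda(S).
\]
Given numbers $x_\tau\ge0$ indexed by the types, let $x(C)$ be the sum of $x_a$ over the types $a$ that are rooted at the anchor of $C$ and contain all pieces of $C$. We call $x$ a \emph{profile} if
\begin{enumerate}[label=(P\arabic*)]
\item for every type $\tau$ and every port $S$ of $K_\tau$, we have $x_\tau=\sum_a x_a$, summed over the types $a$ that are rooted at the anchor of $S$ and offer $\tau$;
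\item $x(C)\le\lambda(C)$ for every member $C\subseteq K_m$, with equality if $C$ is a single vertex.
\end{enumerate}
One should think of $\Lambda x_\tau$ as the number of pieces of type $\tau$ in a graph whose vertices are split into $m$ equal color classes. The \emph{cost} and \emph{$H$-density} of a profile are
\begin{align}
 \Ent(x)&:=\sum_\tau x_\tau\Bigl[(1-r(K_\tau))(\log x_\tau-1)-\log\kappa(K_\tau)\Bigr]
 +\sum_{\text{pieces }K\subseteq K_m}\kappa(K)\prod_{S\text{ port of }K}x(S),\label{eq:cost}\\
 t(H,x)&:=m^{-v(H)}\sum_{\phi:V(H)\hookrightarrow[m]}\ \prod_{B\text{ block of }H}\frac{x(\phi B)}{\lambda(\phi B)}.\notag
\end{align}
Let $\Phi_m(\eta)$ be the minimum of $\Ent(x)$ over the profiles with $t(H,x)\le\eta$, and set
\[
 \Phi(\eta):=\lim_{\delta\downarrow0}\liminf_{m\to\infty}\Phi_m(\eta+\delta).
\]
This function depends only on $H$ and the numbers $c(F)$.

\begin{theorem}\label{thm:main}
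For every $H$, every $p$ as above, and every $\eta\in[0,1)$,
\[
 -\frac1\Lambda\log\Pr\bigl(N_H\le\eta\,\E N_H\bigr)\longrightarrow\Phi(\eta).
\]
\end{theorem}

The formula simplifies at most densities. Call $p$ \emph{generic} if a single vertex is not leading and no leading subgraph properly contains another. This can fail only when $p\asymp n^{-\alpha}$ with $\alpha$ in a finite set determined by $H$.

Let $h(s):=s\log s-s+1$. A \emph{kernel system} $w$ consists of a measurable $\Aut(F)$-invariant function $w_F:[0,1]^{V(F)}\to[0,1]$ for each isomorphism class of leading subgraphs $F$. Put
\[
 t(H,w):=\int_{[0,1]^{V(H)}}\prod_{\text{leading }F\subseteq H}w_F\bigl((y_v)_{v\in V(F)}\bigr)\,dy .
\]

\begin{theorem}\label{thm:generic}
If $p$ is generic then, with the sum over isomorphism classes,
\begin{equation}\label{eq:generic}
 \Phi(\eta)=\inf\Bigl\{\sum_F\frac{c(F)}{|\Aut F|}\int h(w_F):\ t(H,w)\le\eta\Bigr\}.
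\end{equation}
Suppose moreover that there are $k$ leading subgraphs, all isomorphic to $F$. Then $D_n(\eta)=(\Psi(\eta)+o(1))\,\E N_F$, where $\Psi(\eta):=\inf\{\int h(w_F):t(H,w)\le\eta\}$, and the following hold.
\begin{enumerate}[label=\textup{(\roman*)}]
\item There is $\eta_c\in[0,1)$ such that $\Psi(\eta)=h(\eta^{1/k})$ for $\eta\ge\eta_c$ and $\Psi(\eta)<h(\eta^{1/k})$ for $0<\eta<\eta_c$.
\item $\Psi(0)=1-\pi$, where the Tur\'an density $\pi$ is the supremum of the measures of the $\Aut(F)$-invariant sets $A\subseteq[0,1]^{V(F)}$ with $t(H,\mathbf 1_A)=0$.
\end{enumerate}
\end{theorem}

When $F$ is an edge and $H$ is nonbipartite, Chin \cite{Chin} proved that $\Psi$ has a corner at $\eta_c$. Our last result shows that this can fail at lower densities. Let $F_0$ be $K_6$ with the edges $12,13,45$ removed. Let $H_0$ consist of two copies of $F_0$, with vertex $1$ of the first identified with vertex $6$ of the second.

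\begin{theorem}\label{thm:example}
Let $H=H_0$ and $n^{-5/12}\ll p\ll n^{-4/11}$. Then $D_n(\eta)=(\Psi(\eta)+o(1))\,\E N_{F_0}$, where $\Psi(0)=3/4$ and
\[
 \Psi(q^2)=\begin{cases}h(q),& e^{-2}\le q<1,\\[2pt] 1-q\bigl(\cosh\theta+2\theta/\sinh\theta\bigr),&0<q<e^{-2}.\end{cases}
\]
Here $\theta>0$ is the unique solution of $2\theta\coth\theta-\log\cosh\theta=\log(1/q)$. The function $\Psi$ is continuously differentiable on $(0,1)$, and its second derivative jumps at $\eta_c=e^{-4}$.
\end{theorem}

\subsection{Related work}

\subsubsection*{Variational formulas}
The large deviation principle for constant $p$ is due to Chatterjee and Varadhan \cite{CV}, and Chatterjee and Dembo \cite{CD} reached polynomially small $p$. For fixed $\eta$ and $p\to0$, the results of \cite{JW} and \cite{KS} quoted above are the cases $k=1$ and $F=K_2$ of Theorem~\ref{thm:generic}. The solution of the strictly $2$-balanced window in \cite{KP,JPPS3} followed partial results in \cite{JPPS1,JPPS2}. For $p\asymp1/n$, Bordenave and Caputo \cite{BC} proved a large deviation principle for neighborhood statistics. The first sum in \eqref{eq:cost} is modeled on their entropy, and encoding a graph by matching neighborhood types comes from their work.

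\subsubsection*{The optimizers}
The graphon case of \eqref{eq:generic} was studied by Zhao \cite{Zhao}, by Chin \cite{Chin}, and for triangles by Huang and Li \cite{HL}. It has no known explicit solution for general $H$, and we do not provide one. Part (i) of Theorem~\ref{thm:generic} uses the scaling argument of \cite{Zhao,Chin}.

\subsection{Proof overview}

\subsubsection*{Factorization}
After conditioning on a sparse random set of pairs, we show that the probability of containing a small graph factors over its maximal subgraphs of expected count $\Theta(\Lambda)$. When these subgraphs are edges, this is the pinning step of Kozma and Samotij \cite{KS}. The calculus of such subgraphs resembles that of Shelah and Spencer \cite{SS}.

\subsubsection*{Two matching bounds}
To bound the probability from above we expose the pairs in a random order. To bound it from below we grow a graph by a guided random process. This pairing was used in \cite{JPPS3}, and the random order goes back to Radhakrishnan \cite{Rad}.

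The difficulty for general $H$ is that one new edge can complete many overlapping members of different sizes. We mark each piece with its eventual type, so that a partly exposed graph has slots waiting for specified pieces. We then find weights under which each slot created by a new edge contributes a factor of mean one. This identity drives both bounds, and it closes the differential equations of the process.

\subsection{Organization}
Section~\ref{sec:prelim} contains the combinatorial preliminaries. Section~\ref{sec:factor} proves factorization, and Section~\ref{sec:edge} analyzes the addition of one edge. The two bounds are proved in Sections~\ref{sec:upper} and~\ref{sec:lower}, and the theorems are deduced in Section~\ref{sec:end}.

\subsection{Notation}
Unions and intersections of graphs are taken on both vertices and edges, so that
\begin{equation}\label{eq:modular}
 \mu(A\cup B)\,\mu(A\cap B)=\mu(A)\,\mu(B).
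\end{equation}
Deleting edges never deletes vertices. Two graphs \emph{meet} if their intersection is nontrivial. An edge of a piece $K$ that lies in no port is an \emph{own edge}, and $\ell(K)$ is the number of these. Unless stated otherwise, $S$ ranges over the ports of the piece under discussion. All parameters are fixed as $n\to\infty$.

\section{Preliminaries}\label{sec:prelim}

\subsection{Tight graphs}
It suffices to prove Theorem~\ref{thm:main} along subsequences on which $c(J):=\lim\mu(J)/\Lambda$ exists for every graph $J$. Call $J$ \emph{admissible} if $c>0$ on all its nontrivial subgraphs. Call it \emph{tight} if it is also nontrivial and $c(J)<\infty$. The tight subgraphs of $H$ are the leading ones. A tight graph other than a single vertex has no isolated vertices.

Let $A,B$ be tight subgraphs of an admissible graph. By \eqref{eq:modular}, $A\cup B$ is tight if and only if $A$ and $B$ meet, and then $A\cap B$ is tight as well. If they do not meet they share at most one vertex, because $\Lambda=o(n^2)$. Consequently the maximal tight subgraphs of an admissible graph $J$, its \emph{blocks}, do not meet one another. Neither do the ports of a piece. An edge of $J$ in no block is \emph{free}, and $f(J)$ denotes the number of free edges.

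\begin{lemma}\label{lem:glue}
Let $J$ be admissible and let $L$ be a tight graph meeting $J$. If $J\cap L$ is not tight, then $\mu(J\cup L)=o(\mu(J))$. If it is tight, then $\mu(J\cup L)\asymp\mu(J)$ and $J\cup L$ is admissible. In that case the blocks of $J\cup L$ are those of $J$, with $L$ added to the one containing $J\cap L$.
\end{lemma}

\begin{proof}
The statements about $\mu$ follow from \eqref{eq:modular}. Let $X=J\cap L$ be tight. For $A\subseteq J\cup L$ we have
\[
 \mu(A)=\mu(A\cap J)\frac{\mu((A\cap L)\cup X)}{\mu(X)}=\mu(A\cap L)\frac{\mu((A\cap J)\cup X)}{\mu(X)}.
\]
Both fractions are bounded away from zero, which gives admissibility. If $A$ is tight and lies in neither $J$ nor $L$, then $A\cap L$ is nontrivial, so $(A\cap J)\cup X$ is tight. Hence $A\cap J$ lies in the block containing $X$.
\end{proof}

A \emph{cluster} is a union of members, each meeting the union of the earlier ones. By Lemma~\ref{lem:glue}, a cluster either has $\mu=o(\Lambda)$ or is a complex, and complexes are tight. In the next two lemmas, pieces and ports are defined with tight graphs in place of members. Part (a) below shows that this makes no difference for a complex.

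\begin{lemma}\label{lem:tree}
Let $U$ be tight.
\begin{enumerate}[label=\textup{(\alph*)}]
\item A piece contained in the union of two tight subgraphs of $U$ is contained in one of them.
\item $U$ is the union of its pieces, and $T(U)$ is a tree for any choice of anchors.
\item If $\nu(A\cup B)+\nu(A\cap B)=\nu(A)+\nu(B)$ whenever tight $A,B\subseteq U$ meet, then $\nu(U)=\sum_K(\nu(K)-\sum_S\nu(S))$, summed over the pieces of $U$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $K\subseteq A\cup B$ be a piece. If $K$ does not meet $A$ then $K\subseteq B$, and vice versa. Otherwise $K$ is the union of the tight graphs $K\cap A$ and $K\cap B$, so it equals one of them. This proves (a).

We prove (b) and (c) by induction. If $U$ is a piece, then $T(U)$ consists of the disjoint trees $T(S)$, each joined once to $U$. Otherwise $U=A\cup B$ with $A,B$ tight and smaller. By (a), $T(U)$ is then the union of the trees $T(A)$ and $T(B)$, whose intersection is the tree $T(A\cap B)$. Both statements follow in either case.
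\end{proof}

We use (c) with $\nu=1$, $\nu=v$ and $\nu=\log\lambda$. The first gives $\sum_K(1-r(K))=1$, and the last gives $\lambda(C)=\prod_{K\subseteq C}\kappa(K)$.

Let $e$ be an edge of a tight graph $U$. The smallest tight subgraph through $e$ is the unique piece $K_0$ having $e$ as an own edge. Every other piece $K$ through $e$ has exactly one port $K^-$ through $e$. The ports that avoid $e$, of all pieces through $e$, are the \emph{side ports}.

\begin{lemma}\label{lem:side}
Each block of $U-e$ contains exactly one side port, counted with multiplicity. The free edges of $U-e$ are the own edges, other than $e$, of the pieces through $e$.
\end{lemma}

\begin{proof}
Given a block $B$, choose a minimal tight $K\subseteq U$ that contains $e$ and meets $B$. Suppose $K=A_1\cup A_2$ with $A_1,A_2$ tight and smaller, and $e\in A_1$. By minimality $A_1$ does not meet $B$, so $A_2$ meets $B$ and avoids $e$. Then $A_2\subseteq B$, which is impossible because $A_1$ meets $A_2$. So $K$ is a piece. The graph $K\cap B$ lies in a port of $K$, which avoids $e$ by minimality and hence lies in $B$.

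Suppose there are $k$ pieces through $e$, with $s$ side ports in all, and $b$ blocks. Every other piece lies in exactly one block. Applying $\sum_K(1-r(K))=1$ to $U$ and to each block gives $k-(k-1+s)+b=1$, so $b=s$. Finally, an edge lies in a block exactly when the piece owning it avoids $e$.
\end{proof}

\subsection{Marked graphs}
Fix a coloring $\chi:[n]\to[m]$ whose classes have size $(1+o(1))n/m$. A graph $J$ is \emph{rainbow} if $\chi$ is injective on it, and then $\chi(J)\subseteq K_m$ is its \emph{pattern}. Anchors of rainbow members are defined through their patterns. A \emph{marking} of a graph $G$, all of whose pieces are rainbow, gives each piece $K$ a type $\tau(K)$ with root $\chi(K)$. It is \emph{valid} if
\begin{enumerate}[label=(V\arabic*)]
\item the type of each piece is offered by the anchors of all its ports;
\item distinct pieces with the same pattern have no common port;
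\item distinct pieces have no common own edge.
\end{enumerate}
A \emph{slot} is a pair $(C,\tau)$ such that $C\subseteq G$ is a member, $\chi(C)$ is a port of $K_\tau$, and the anchor of $C$ offers $\tau$. It is \emph{filled} if $C$ is a port of a piece of type $\tau$, and \emph{open} otherwise.

\begin{lemma}\label{lem:valid}
The following hold in a validly marked graph.
\begin{enumerate}[label=\textup{(\alph*)}]
\item Every member $C$ is rainbow, and the type of each piece of $C$ contains the patterns of all pieces of $C$.
\item A member is determined by its pattern and any one of its atoms. Each edge and each atom lies in $O_m(1)$ members.
\item Suppose that every atom within skeleton distance $R$ of the atom $A$ is adjacent to a piece of each type it offers. Then $\tau(A)$ is the set of patterns of the pieces within distance $R+1$ of $A$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first show by induction that rainbow members with the same pattern and a common atom coincide. If they are pieces other than atoms, their ports containing that atom coincide, and (V2) applies. If the pattern is a union of two smaller members, the parts containing the atom coincide. The other parts then share an atom, and so they coincide too.

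The types of adjacent pieces agree on the ball of radius $R$ around the one that is not an atom. By induction on $j$, a piece at distance $j$ from $K$ therefore has its pattern in $\tau(K)$, within distance $j$ of the root, provided $j$ is at most the radius of $\tau(K)$. Under the hypothesis of (c), the same induction shows that every pattern in $\tau(A)$ is realized. This proves (c) and the second half of (a).

For a member $C$, the map $K\mapsto\chi(K)$ from $T(C)$ into the type of one of its pieces is a locally injective homomorphism of trees, so it is injective. The union of the images is a tight subgraph of a complex. By Lemma~\ref{lem:tree}(a), its pieces are exactly those images. By Lemma~\ref{lem:tree}(c) it has $v(C)$ vertices, so $C$ is rainbow. Lastly, (V3) implies that all members through an edge have a common atom, which completes (b).
\end{proof}

\subsection{Regularity}
A \emph{box} is a product of color classes. For an array $\varphi:[n]^v\to[0,1]$ and a box $Q$, let $\bar\varphi_Q$ be the mean of $\varphi$ on $Q$. Let $\gamma_Q(\varphi)$ be the maximum of $|Q|^{-1}|\sum_{Q'}(\varphi-\bar\varphi_Q)|$ over product sets $Q'\subseteq Q$.

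We use the weak hypergraph regularity lemma \cite{Chung,KNRS} in its standard form for several weighted arrays. Given $\gamma>0$, boundedly many arrays, and an equitable coloring with boundedly many colors, there is an equitable refinement with boundedly many colors for which $\avg_Q\gamma_Q(\varphi)\le\gamma$ for each array. The bound does not depend on $n$ or on the arrays.

If $[0,1]$-valued arrays $\varphi_i$ depend on sets of coordinates that pairwise share at most one element, then on any box
\begin{equation}\label{eq:counting}
 \Bigl|\avg\prod_i\varphi_i-\prod_i\bar\varphi_i\Bigr|\le\sum_i\gamma(\varphi_i).
\end{equation}
To see this, replace the factors by their means one at a time. Once the coordinates not used by $\varphi_i$ are fixed, every other factor depends on at most one variable.

\begin{lemma}\label{lem:removal}
For every $\varepsilon>0$ there is $\delta>0$ with the following property for large $n$. Give weights $u_B\in[0,1]$ to the copies in $K_n$ of the blocks of $H$, and suppose that $\prod_Bu_B$ has average at most $\delta$ over the copies of $H$. Then there is a family $\cZ$ with $\sum_{B\in\cZ}u_Bn^{-v(B)}\le\varepsilon$ such that every map $V(H)\to[n]$ that is injective on each block sends some block into $\cZ$. If single vertices are blocks and have weight $1$, none of them lies in $\cZ$.
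\end{lemma}

\begin{proof}
Choose $\gamma\ll\varepsilon'\ll\varepsilon$ and regularize with $m\ge1/\varepsilon'$ colors. Put a copy in $\cZ$ if it is not rainbow, or if its box has mean below $\varepsilon'$ or has $\gamma_Q>\sqrt\gamma$. The weight of $\cZ$ is $O(\varepsilon'+\sqrt\gamma)$. If $H$ has $k$ blocks and some map avoids $\cZ$, then \eqref{eq:counting} shows that the average is at least $m^{-v(H)}(\varepsilon'^k-k\sqrt\gamma)-o(1)$. Take $\delta$ smaller than this.
\end{proof}

\section{Factorization over blocks}\label{sec:factor}

Let $G=G_n$ be a random graph on $[n]$, possibly marked, and let $t\in[0,1]$. We write $(J,\xi)\subseteq G$ when $J\subseteq G$ and the marks on $J$ are $\xi$. We call $G$ \emph{$t$-factorized} if $\Pr(J\subseteq G)\le(\beta p)^{e(J)}$ for a constant $\beta$ and all $J\subseteq K_n$, and if for every admissible $J_0$,
\begin{equation}\label{eq:factor}
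 \sum_{J\cong J_0}\sum_\xi\Bigl|\Pr\bigl((J,\xi)\subseteq G\bigr)-(tp)^{f(J)}\prod_{B\text{ block of }J}\Pr\bigl((B,\xi)\subseteq G\bigr)\Bigr|=o(\mu(J_0)).
\end{equation}

\subsection{Pinning}

\begin{proposition}\label{prop:pin}
Let $\mathcal E$ be a decreasing event with $D:=-\log\Pr(\mathcal E)=O(\Lambda)$. There are a set $W$ of $o(n^2)$ pairs and a random graph $G\in\mathcal E$, avoiding $W$, which is $1$-factorized with $\beta=1$. Its relative entropy with respect to $G(n,p)\setminus W$ is at most $D+o(\Lambda)$.
\end{proposition}

\begin{proof}
Let $G^*$ be $G(n,p)$ conditioned on $\mathcal E$, and let $Y_J$ indicate $J\subseteq G^*$. For $J$ avoiding a set $W$ of pairs put $u_J^W:=p^{-e(J)}\E[Y_J\mid G^*\cap W]$. Harris's inequality gives $u_J^W\le1$.

Fix an integer $k\ge2$ and let $\sigma=k^{-2}$. Starting from $W_0=\varnothing$, form $W_{j+1}$ by adding each remaining pair to $W_j$ independently with probability $\sigma$. Let $(W,W')=(W_j,W_{j+1})$ for a uniformly random $0\le j<k$.

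Let $J$ be admissible. Let $C$ be either a block with an edge or a free edge, and let $J'$ be $J$ with the edges of $C$ deleted. Put $b_C=u_C^W$ for a block and $b_C=1$ for a free edge. Summing over labeled copies that avoid $W$, we bound
\[
 \Delta:=n^{-v(J)}\,\E\sum|u_J^W-u_{J'}^Wb_C|
 =\mu(J)^{-1}\,\E\sum\pm Y_{J'}\bigl(Y_C-p^{e(C)}b_C\bigr),
\]
where the signs are determined by $W$ and $G^*\cap W$.

Given $W$ and $G^*$, the event that $E(J')\subseteq W'$ and $E(C)\cap W'=\varnothing$ has probability $\sigma^{e(J')}(1-\sigma)^{e(C)}$. Insert its indicator into each term, and condition on $W$, $W'$ and $G^*\cap W'$. This gives
\begin{equation}\label{eq:Delta}
 \Delta\le(1-\sigma)^{-e(C)}n^{-v(C)}\,\E\sum_{C\text{ avoiding }W'}X_C\,|u_C^{W'}-b_C|.
\end{equation}
Here $X_C$ is $\sigma^{-e(J')}\mu(C)/\mu(J)$ times the number of extensions of $C$ to a labeled copy of $J$ with $E(J')\subseteq G^*\cap(W'\setminus W)$. Classifying pairs of extensions by their intersection, we get
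\[
 \E X_C^2\le1+O_k\Bigl(\sum_{C\subsetneq A\subseteq J}\mu(C)/\mu(A)\Bigr).
\]

If $C$ is a block, this is $1+o(1)$. Given the sets $W_j$, the sequence $u_C^{W_j}$ is a $[0,1]$-valued martingale for as long as $C$ avoids $W_j$. Its expected squared increments sum to at most $1$. Cauchy--Schwarz in \eqref{eq:Delta} now gives $\Delta\le O(k^{-1/2})+o(1)$.

If $C$ is a free edge, then no subgraph of $J$ containing it is tight, so $\E X_C^2=o(n^2p/\Lambda)$. For $u\le1$, the relative entropy of $\mathrm{Ber}(pu)$ with respect to $\mathrm{Ber}(p)$ is at least $p(1-u)^2/2$. The chain rule and superadditivity of relative entropy therefore give $\E\sum_{e\notin W'}(1-u_e^{W'})^2\le2D/p$. Hence $\Delta^2=o(D/\Lambda)=o(1)$.

Delete the free edges of $J$ one at a time, and then the edges of its blocks, one block at a time. The preceding bounds show that $|u_J^W-\prod_Bu_B^W|$ has expected average $O(k^{-1/2})+o(1)$. Letting $k\to\infty$ slowly makes this tend to zero for every admissible $J$, with $\E|W|=o(n^2)$.

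Given $W$ and $G^*\cap W$, the relative entropy of $G^*\setminus W$ is minus the logarithm of the probability of $\mathcal E$ in $G(n,p)$ given the same edges on $W$. By Bayes' rule it exceeds $D+\sqrt\Lambda$ with probability at most $\exp(-\sqrt\Lambda)$. Markov's inequality and a diagonal argument let us fix $W$ and $G^*\cap W$ so that all these bounds hold. Take $G=G^*\setminus W$ under this conditioning. The copies that use $W$ form a fraction $o(1)$ of all copies, so they do not affect \eqref{eq:factor}.
\end{proof}

\subsection{Neighborhoods}
For a tight $B\subseteq G$ put $N_0(B)=B$. Let $N_{j+1}(B)$ be the union of $N_j(B)$ and all members in $G$ that meet it, together with the marks.

\begin{lemma}\label{lem:local}
Let $G$ be $t$-factorized, and suppose that every edge and atom lies in boundedly many members. For each fixed $j$, \eqref{eq:factor} remains true when $\xi$ specifies the marked graph $N_j(B)$ for every block $B$.
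\end{lemma}

\begin{proof}
The graphs $N_j(B)$ have bounded size. By M\"obius inversion, the indicator that $B\subseteq G$ and $N_j(B)=N$ is a linear combination, with bounded coefficients, of indicators of $N'_B\subseteq G$. Here $N'_B\supseteq N$ is a marked graph of bounded size, obtained from $B$ by successively adding members that meet the current graph. Multiply these expansions, and put $J'=J\cup\bigcup_BN'_B$.

Suppose that every $N'_B$ is tight and that the added vertex sets are disjoint from one another and from $J$. By Lemma~\ref{lem:glue}, $J'$ is then admissible with blocks $N'_B$, the same free edges as $J$, and $\mu(J')\asymp\mu(J)$. So \eqref{eq:factor} applies to these terms.

In every other term $\mu(J')=o(\mu(J))$, by adding the members one at a time in Lemma~\ref{lem:glue}. The corresponding terms of the product are also negligible. Either some $\mu(N'_B)$ is $o(\Lambda)$, or a coincidence of vertices loses a factor $n$.
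\end{proof}

\section{Adding one edge}\label{sec:edge}

\subsection{The weights}
Let $G$ be validly marked and $t$-factorized, and fix weights $w_\tau\ge0$. For a member $C\subseteq K_n$ define, with sums over the pieces $K\subseteq K_n$ that have $C$ as a port,
\begin{align*}
 \theta(C)&:=\sum_K(tp)^{\ell(K)}\prod_{S\ne C}\Pr(S\subseteq G),\\
 \rho(C,\tau)&:=\sum_{K\text{ of pattern }K_\tau}(tp)^{\ell(K)}\prod_{S\ne C}\Pr\bigl((S,\tau)\text{ is an open slot}\bigr).
\end{align*}
Both are bounded, since $\mu(K)\asymp\mu(C)$. Put $b(C,\tau):=(1+w_\tau\rho(C,\tau))^{-1}$. For a validly marked member $C$ set
\[
 z(C):=\exp(\theta(C))\prod_{\text{slots }(C,\tau)}b(C,\tau)\times
 \begin{cases}w_{\tau(C)}&\text{if $C$ is a piece,}\\1&\text{otherwise.}\end{cases}
\]
For $e\notin G$, an \emph{extension} $\alpha$ is a valid marking of $G+e$ that extends the marking of $G$. Define
\[
 g_e(\alpha):=\prod_{\text{members }C:\ e\in C\subseteq G+e}z(C),\qquad g_e:=\sum_\alpha g_e(\alpha).
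\]
For $e\in G$ we allow one trivial extension, of weight $1$. By Lemma~\ref{lem:valid}(b), $g_e$ is bounded in terms of $m$, $\max w_\tau$ and $\max\theta$. For a validly marked member $(C,\xi)$ through $e$, its \emph{creation rate} is
\[
 \Gamma(C,\xi,e):=p\,\E\sum_\alpha g_e(\alpha)\mathbf 1\bigl[e\notin G,\ (C,\xi)\subseteq(G+e,\alpha)\bigr].
\]

\begin{proposition}\label{prop:edge}
Up to errors whose absolute values sum to $o(\Lambda)$ over all $(C,\xi,e)$,
\begin{multline}\label{eq:creation}
 \Gamma(C,\xi,e)=p(tp)^{f(C-e)}\prod_Kw_{\tau(K)}\prod_{K\ne K_0}b(K^-,\tau(K))\\
 \times\prod_K\ \prod_{S\text{ side port of }K}\Pr\bigl((B_S,\xi)\subseteq G,\ (S,\tau(K))\text{ is open}\bigr).
\end{multline}
Here $K$ ranges over the pieces of $C$ through $e$, and $B_S$ is the block of $C-e$ containing $S$. Moreover, with $K$ now ranging over the pieces in $K_n$,
\begin{equation}\label{eq:total}
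 \sum_ep\,\E[1-g_e]=\sum_K\ \sum_{e\text{ own edge of }K}\Bigl(p(tp)^{\ell(K)-1}\prod_S\Pr(S\subseteq G)-\sum_\xi\Gamma(K,\xi,e)\Bigr)+o(\Lambda).
\end{equation}
\end{proposition}

\begin{proof}
Distinct pieces with a common own edge have a union with $\mu=o(\Lambda)$. Thus the cases in which (V3) fails for $G+e$ contribute $o(\Lambda)$ to all sums, and we ignore them. Now $g_e=1$ unless $e\notin G$ is an own edge of a piece $K_0\subseteq G+e$. The blocks of $K_0-e$ are the ports of $K_0$, so \eqref{eq:total} follows from \eqref{eq:factor}. We prove \eqref{eq:creation} in three steps.

\emph{The exploration.} Fix $e$ and $K_0$, and suppose that $e\notin G$ and $K_0-e\subseteq G$. Call the marked graph $N_1(S)$, computed in $G$, the \emph{halo} of $S$. Let $U$ initially consist of $K_0$ and the halos of its ports. Process the members $C$ with $e\in C\subseteq U$ one at a time, always choosing one with fewest edges. To process $C$, find all pieces of $G+e$ having $C$ as a port, and add them to $U$ together with the halos of their other ports.

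Every member $C$ through $e$ in $G+e$ ends up in $U$. Indeed, its pieces through $e$ are found by induction on size, and by Lemma~\ref{lem:side} each block of $C-e$ lies in the halo of a side port. We give each outcome of the exploration $p$ times its probability as its \emph{mass}.

Define an \emph{ideal} exploration, of total mass $p(tp)^{\ell(K_0)-1}\prod_S\Pr(S\subseteq G)$, as follows. When $C$ is processed, each possible $K$ is found independently with probability $(tp)^{\ell(K)}\prod_{S\ne C}\Pr(S\subseteq G)$. Each halo is sampled independently from its law given $S\subseteq G$.

Call an outcome \emph{proper} if all halos are tight, and if each added piece or halo shares with the current graph only the vertices of the port along which it is added. In a proper outcome $U$ is a complex. By Lemma~\ref{lem:tree}(a), its pieces through $e$ are $K_0$ and the pieces found, and its other pieces lie in halos. By Lemma~\ref{lem:side}, the halos are therefore exactly the blocks of $U-e$. In particular,
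\begin{itemize}
\item[($*$)] a member $C\supseteq K_0$ lies in $U$ if and only if its other pieces through $e$ have been found and each block of $C-e$ lies in the halo of its side port.
\end{itemize}

\emph{Comparison.} We claim that the real and ideal masses differ by $o(\Lambda)$ in total variation, summed over $e$ and $K_0$.

By ($*$), processing $C$ creates only members with more edges than $C$. So a proper ideal exploration has at most $e(H)$ generations. Halos have bounded size and each processed member yields $O(1)$ pieces in expectation. Hence, outside mass $\varepsilon\Lambda$, the exploration ends or becomes improper before exceeding a size that depends only on $\varepsilon$. Becoming improper within bounded size has ideal mass $o(\Lambda)$, since it requires a halo with $\mu=o(\Lambda)$ or a coincidence of vertices. The total real and ideal masses agree up to $o(\Lambda)$. It therefore suffices to compare proper outcomes of bounded size.

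Such an outcome occurs when $e\notin G$, $U-e\subseteq G$, the halos are as prescribed, and $X=0$. Here $X$ counts the pieces of $G+e$ that are not contained in $U$ and have a port $C$ with $e\in C\subseteq U$. Dropping the condition $e\notin G$ costs $O(p\Lambda)$.

Consider the $j$th factorial moment of $X$, a sum over distinct pieces $K_1,\dots,K_j$. By Lemma~\ref{lem:glue}, we may restrict to terms in which each $K_i$ has tight intersection with $U\cup K_1\cup\dots\cup K_{i-1}$. That intersection contains a port of $K_i$, and it is not $K_i$ by Lemma~\ref{lem:tree}(a), so it equals the port. After deleting $e$, the blocks of the union are the halos and the side ports of the $K_i$, as before. Lemma~\ref{lem:local} now evaluates the factorial moment, on the event that $U-e\subseteq G$ with the prescribed halos, as
\[
 (tp)^{f(U-e)}\prod_{\text{side ports }S}\Pr(S\subseteq G\text{ with the prescribed halo})\,
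 \Bigl(\sum_{e\in C\subseteq U}\theta(C)\Bigr)^j,
\]
with summed error $o(\Lambda/p)$. By the Bonferroni inequalities, imposing $X=0$ replaces the last factor by $\exp(-\sum_C\theta(C))$. Multiplied by $p$, this is the ideal mass up to a factor $1+o(1)$, which proves the claim.

\emph{Reweighting.} On a proper outcome, the extensions and their weights are determined by the outcome. Since the weights are bounded, we may compute in the ideal exploration. First choose the type of $K_0$, which contributes $w_{\tau(K_0)}$ and requires its ports to be open slots for that type.

When a member $C$ is processed, validity requires exactly the following. Each piece found must fill a slot $(C,\tau)$, no slot may be filled twice, and the other ports of that piece must be open slots for $\tau$. Multiply the indicator of this event by $\exp(\theta(C))\prod_\tau b(C,\tau)$ and by $w_\tau$ for each filled slot. The product of all these factors, together with $w_{\tau(K_0)}$, is $g_e(\alpha)$. Given the past, the factor belonging to $C$ has mean
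\[
 (1+o(1))\exp(-\theta(C))\prod_\tau\bigl(1+w_\tau\rho(C,\tau)\bigr)\cdot\exp(\theta(C))\prod_\tau b(C,\tau)=1+o(1).
\]
Valid outcomes have bounded size. Up to negligible errors, the reweighted exploration is therefore again a random process. In it, the slots are treated independently. A given piece $K$ fills $(C,\tau)$ with probability
\[
 b(C,\tau)\,w_\tau\,(tp)^{\ell(K)}\prod_{S\ne C}\Pr((S,\tau)\text{ is an open slot}),
\]
and the halos of its side ports are sampled conditionally on these events. By ($*$), a given marked member is created exactly when specified pieces fill specified slots and their halos contain specified marked blocks. Multiplying the probabilities gives \eqref{eq:creation}.
\end{proof}

\subsection{The cost as an integral}
For a profile $x$ and a type $\tau$ with $x_\tau>0$ and root $K$, put
\begin{equation}\label{eq:w}
 s_{K,S}:=t^{e(K)-e(S)},\qquad w_\tau(t):=\frac{x_\tau^{1-r(K)}}{\kappa(K)\prod_S(1-s_{K,S})}.
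\end{equation}
Summing over such types whose root has an edge, define
\[
 \mathcal J(t):=\sum_\tau x_\tau\Bigl[e(K)t^{e(K)-1}\log w_\tau(t)+\sum_Se(S)t^{e(S)-1}\log(1-s_{K,S})-\ell(K)t^{e(K)-1}\Bigr].
\]
Let $\Ent_0:=\sum_ax_a\log(x_a/\kappa(K_a))$, summed over the types rooted at a single vertex, if there are any. For $0\le i<j$, integration by parts gives
\[
 \int_0^1(t^i-t^j)'\log(1-t^{j-i})\,dt=1-i/j.
\]
Using $\ell(K)+\sum_Se(S)=e(K)$ and (P2), we obtain
\begin{equation}\label{eq:integral}
 \Ent(x)=\Ent_0+\int_0^1\mathcal J(t)\,dt+\sum_{K\subseteq K_m:\ e(K)\ge1}\kappa(K)\prod_Sx(S).
\end{equation}

The last term will arise as follows. Suppose that $\Pr(C\subseteq G)=(tp)^{e(C)}u_C$ for all members, and put
\[
 \Theta(t):=\sum_{K\subseteq K_n:\ e(K)\ge1}(tp)^{e(K)}\prod_Su_S .
\]
The same count of edges gives
\begin{equation}\label{eq:meanfield}
 \sum_Ce(C)t^{e(C)-1}p^{e(C)}u_C\,\theta(C)+\sum_K\ell(K)t^{e(K)-1}p^{e(K)}\prod_Su_S=\Theta'(t).
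\end{equation}

\section{The upper bound on the probability}\label{sec:upper}

\begin{proposition}\label{prop:upper}
For every $\eta\in[0,1)$ we have $\liminf D_n(\eta)/\Lambda\ge\Phi(\eta)$.
\end{proposition}

\begin{proof}
We work along a subsequence attaining the lower limit. Fix a large $m_0$, then a small $\varepsilon$, and then a much smaller $\gamma$.

\emph{Cleaning.} Fix an equitable coloring $\chi_0$ with $m_0$ colors. Call a graph \emph{clean} if all its clusters of at most $2R+3$ members are rainbow and all its clusters with at most $m_0$ vertices are tight. The expected number of forbidden subgraphs in $G(n,p)$ is $O(\Lambda/m_0)+o(\Lambda)$. By Harris's inequality, the decreasing event $\mathcal E$ of being clean and lying in $\cL(\eta)$ satisfies
\[
 D:=-\log\Pr(\mathcal E)\le D_n(\eta)+O(\Lambda/m_0)+o(\Lambda).
\]
Let $G$ and $W$ be given by Proposition~\ref{prop:pin}. Each skeleton ball of radius $R+1$ in $G$ spans a rainbow complex. So every piece has a true type, the true types form a valid marking, and all slots are filled. The same holds for any refinement $\chi$ of $\chi_0$. We number its colors compatibly with $\chi_0$, so that the anchors do not change.

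\emph{The profile.} For each $\chi_0$-type, consider the array indexed by copies $N$ of the graph it spans, with the right colors. Its entry is $p^{-e(N)}$ times the probability that $N\subseteq G$ and that $N$ realizes this type at its root. These entries lie in $[0,1]$. Choose $\chi$, with $m\ge m_0$ colors, by regularizing these arrays and the arrays $u_C:=p^{-e(C)}\Pr(C\subseteq G)$ with accuracy $\gamma$. From now on mark $G$ by its $\chi$-types.

Pass to a subsequence on which $m$ is constant and the expected number of pieces of each type $\tau$, divided by $\Lambda$, has a limit $x_\tau$. Double counting gives (P1). Also $x(C)/\lambda(C)$ is the limiting mean of $u$ on the box of $C$, which gives (P2). Factorization and \eqref{eq:counting} yield
\begin{equation}\label{eq:regular}
 t(H,x)\le\eta+O(\gamma),\qquad
 \frac{\Theta(1)}\Lambda\ge\sum_{K\subseteq K_m:\ e(K)\ge1}\kappa(K)\prod_Sx(S)-O(\gamma)-o(1).
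\end{equation}

Each $\tau$ that refines a $\chi_0$-type corresponds to a box in one of the arrays. Write $\varphi_\tau$ for the array on that box, $\bar\varphi_\tau$ for its mean, and $\gamma_\tau$ for its discrepancy. If $\tau$ spans the graph $N$, put $\lambda_\tau=c(N)m^{-v(N)}$. Then
\[
 x_\tau=\lambda_\tau\bar\varphi_\tau+o(1),\qquad \sum_\tau\lambda_\tau=O_{m_0}(1),\qquad\sum_\tau\lambda_\tau\gamma_\tau=O_{m_0}(\gamma).
\]

\emph{Exposure.} Give the pairs independent uniform times in $[0,1]$. Let $G_t$ consist of the edges of $G$ with time less than $t$, with the marks inherited from $G$. By Lemma~\ref{lem:local} the marked graph $G$ is $1$-factorized, so $G_t$ is $t$-factorized. Apply Section~\ref{sec:edge} to $G_t$. Use the weights \eqref{eq:w} with $x_\tau$ replaced by $x_\tau+\varepsilon\lambda_\tau$, and weight zero for types that refine no $\chi_0$-type.

Fix $\delta>0$. Given the times, generate a random graph on the pairs outside $W$ as follows. If vertices are atoms, mark each independently according to the average law of the marks in its color class. Then go through the pairs in order. At a time $t\le1-\delta$, add $e$ with extension $\alpha$ with probability $pg_e(\alpha)/(1-p+pg_e)$, computed in the current graph with the weights $z$ of time $t$. Add later pairs with probability $p$.

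The probability of producing a given clean graph is at least the probability of producing it with its true marks. The relative entropy of $G$ with respect to this procedure is nonnegative. Averaging over the times, and using $\log(1-p+pg)\le p(g-1)$, we get
\begin{equation}\label{eq:gibbs}
 D+o(\Lambda)\ge\Lambda\Ent_0+\int_0^{1-\delta}\Bigl(\sum_Ce(C)t^{e(C)-1}\,\E\bigl[\mathbf 1[C\subseteq G]\log z(C)\bigr]+\sum_ep\,\E[1-g_e]\Bigr)dt.
\end{equation}
In the last sum we have included the pairs of $W$ and evaluated $g_e$ in $G_t$ rather than $G_t-e$. Both changes cost $o(\Lambda)$.

\emph{Evaluation.} Let $\tau$ have root $K$ with $r$ ports. For a copy $S$ of a port with the right pattern, let $\varphi_\tau(S)$ be the average of $\varphi_\tau$ over the coordinates outside $S$. Since each slot of $G$ is filled exactly once,
\[
 \Pr\bigl((S,\tau)\text{ is a slot of }G\bigr)=p^{e(S)}\frac{\lambda_\tau}{\lambda(S)}\bigl(\varphi_\tau(S)+o(1)\bigr).
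\]
Such a slot is present and open in $G_t$ with probability $t^{e(S)}(1-s_{K,S})$. For a port $C$, and with $s=s_{K,C}$, it follows that
\[
 w_\tau\rho(C,\tau)=\frac s{1-s}\,q(C)+o(1),\qquad
 q(C):=(\bar\varphi_\tau+\varepsilon)^{1-r}\avg_{K\supset C}\prod_{S\ne C}\varphi_\tau(S).
\]
Hence $\log b(C,\tau)\ge\log(1-s)-s(q(C)-1)-o(1)$. By \eqref{eq:counting},
\begin{equation}\label{eq:q}
 \avg_C\varphi_\tau(C)q(C)=(\bar\varphi_\tau+\varepsilon)^{1-r}\avg_K\prod_S\varphi_\tau(S)\le\bar\varphi_\tau+r\gamma_\tau\varepsilon^{1-r}.
\end{equation}
So the expected sum of $\log b(C,\tau)$ over the slots of $G$ with this $\tau$ and this port pattern is at least
\[
 \Lambda\bigl(x_\tau\log(1-s)-r\lambda_\tau\gamma_\tau\varepsilon^{1-r}-o(1)\bigr).
\]
By \eqref{eq:creation} and \eqref{eq:q}, the creation rates of type $\tau$ in \eqref{eq:total} sum to at most
\[
 \Lambda\,\ell(K)t^{e(K)-1}\bigl(x_\tau+\varepsilon\lambda_\tau+r\lambda_\tau\gamma_\tau\varepsilon^{1-r}\bigr)+o(\Lambda).
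\]
This bound also holds for atoms. Replacing $x_\tau$ by $x_\tau+\varepsilon\lambda_\tau$ in the weights changes $x_\tau\log w_\tau$ by $O(\varepsilon\lambda_\tau)$. Together with \eqref{eq:meanfield}, these estimates show that the integrand in \eqref{eq:gibbs} is at least
\[
 \Lambda\bigl(\mathcal J(t)-O_{m_0}(\varepsilon)-o(1)\bigr)+\Theta'(t).
\]

Let $n\to\infty$, using dominated convergence, and then let $\delta\to0$. By \eqref{eq:integral} and \eqref{eq:regular},
\[
 \Phi_m(\eta+O(\gamma))\le\Ent(x)\le\liminf D_n(\eta)/\Lambda+O(1/m_0)+O_{m_0}(\varepsilon).
\]
Since $m\ge m_0$, and $1/m_0$, $\varepsilon$, $\gamma$ can successively be taken arbitrarily small, the proposition follows.
\end{proof}

\section{The lower bound on the probability}\label{sec:lower}

\begin{proposition}\label{prop:lower}
There is a constant $C_0$, depending only on $H$ and the numbers $c(F)$, such that every profile $x$ on $m$ colors with $t(H,x)+C_0/m\le\eta<1$ satisfies
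\[
 \limsup D_n(\eta)/\Lambda\le\Ent(x)+C_0/m.
\]
\end{proposition}

We fix $x$ and use only types with $x_\tau>0$. By (P1), such types offer only types with the same property. For a validly marked member $(C,\xi)$ in $K_m$ put
\[
 x(C,\xi):=\prod_{K\subseteq C}x_{\tau(K)}^{1-r(K)}.
\]
If $B\subseteq C$ are members, and the types in a valid marking $\xi$ of $B$ contain all pieces of $C$, then
\begin{equation}\label{eq:markov}
 \sum_{\xi'\text{ extending }\xi}x(C,\xi')=x(B,\xi).
\end{equation}
Indeed, extend $\xi$ outward along the tree $T(C)$. The type $\tau$ of each new piece is determined by the atom from which it is reached. By (P1), summing over the types of its other $r-1$ anchors gives $x_\tau^{r-1}$. All types obtained still contain the pieces of $C$, by the choice of $R$.

With Lemma~\ref{lem:valid}(a), this gives $\sum_\xi x(C,\xi)=x(C)$. It also shows that the markings of $K_\tau$ with type $\tau$ have total weight $x_\tau$. So do the markings of a port $S$ that make $(S,\tau)$ a slot.

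\subsection{The process}
Fix a small $\delta>0$ and then a large integer $M$. Write $G(n,p)$ as the union of $M$ independent copies of $G(n,p')$, where $p'\sim p/M$. Put $t_i=i/M$ and $i_*=\lfloor(1-\delta)M\rfloor$. Let $G_0$ be the empty graph, equitably colored. If vertices are atoms, give each one the type $a$ with probability $x_a/\kappa(K_a)$, among the types rooted at its color.

For $i<i_*$, define $g_e$ from the law of $G_i$ and the weights $w_\tau(t_i)$ of \eqref{eq:w}. In round $i+1$, draw each pair $e$ independently, with extension $\alpha$ with probability $p'g_e(\alpha)$. Consider $G_i$ together with all newly drawn pairs. \emph{Discard} a new pair if it lies with another new pair in a cluster of at most two members. Add the remaining pairs and their marks to obtain $G_{i+1}$.

Each validity condition involves one piece or two pieces that meet, so $G_{i+1}$ is valid. In the rounds after $i_*$, draw every pair with probability $p'$. Let $G^*$ be the graph of all pairs ever drawn, including the discarded ones.

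\begin{lemma}\label{lem:process}
If $g_e\le\beta$ in the first $i$ rounds, for a constant $\beta\ge1$, then $G_i$ is $t_i$-factorized.
\end{lemma}

\begin{proof}
Drive the process by an \emph{input} consisting of the initial marks and $M$ independent uniform variables for each pair. A pair can be drawn only if it is \emph{active}, meaning that one of its variables is at most $\beta p'$. This gives the required upper bound on subgraph probabilities. Put $j=5M$. The outcome on a tight graph $B$ is determined by the input on $N_j(B)$, computed in any graph that contains $B$ and all active pairs.

Fix a copy of an admissible graph $J$ with blocks $B_1,\dots,B_k$. Take $\max(k,1)$ independent inputs, each conditioned on all edges of $J$ being active. Let $\widehat G$ be the union of their active graphs. Outside $J$ it is a binomial random graph of density $O(p)$.

Consider chains of at most $2j$ members in $\widehat G$, in which the first meets $J$ and each later one meets its predecessor. By Lemma~\ref{lem:glue} and a first moment bound, with probability $1-o(1)$ every such chain is added along tight intersections, and so enlarges a single block. On this event the graphs $N_j(B_a)$ do not meet one another, and no member in $\widehat G$ contains a free edge of $J$.

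Given $\widehat G$, the inputs are independent across pairs and vertices, and they are exchangeable at each pair or vertex. We may therefore exchange the first and $a$th inputs on $N_j(B_a)$, for every $a$, without changing their law. It follows that, given that $J$ is active, the outcomes on its blocks are independent up to an error $o(1)$. The free edges have $g_e=1$ throughout and are never discarded, so they are independent as well. Finally, on the same event, the outcome on $B_a$ is unchanged if the input on the other edges of $J$ is resampled. Multiplying by the probability that $J$ is active gives \eqref{eq:factor}.
\end{proof}

Let $y_i(C,\xi)$ be $\Lambda^{-1}$ times the expected number of members in $G_i$ with pattern $C$ and marks $\xi$.

\begin{lemma}\label{lem:ode}
For $i\le i_*$ we have $y_i(C,\xi)=t_i^{e(C)}x(C,\xi)+O_{x,\delta}(1/M)+o(1)$, and $g_e\le\beta$ for a constant $\beta=\beta(x,\delta)$.
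\end{lemma}

\begin{proof}
We use induction on $i$, the case $i=0$ being immediate. As long as the errors are at most $1$, the numbers $\theta(C)$ and $g_e$ are bounded in terms of $x$ and $\delta$. So Lemma~\ref{lem:process} and Proposition~\ref{prop:edge} apply.

The law of $G_i$ is invariant under permutations within color classes. Summing \eqref{eq:creation} over the copies of a pattern $C$, and using $\lambda(C)=\prod_{K\subseteq C}\kappa(K)$, gives $\Lambda$ times
\begin{equation}\label{eq:drift}
 t^{f(C-e)}\prod_{K\ni e}\kappa(K)w_{\tau(K)}\prod_{K\ni e,\ K\ne K_0}b(K^-,\tau(K))\prod_{\text{side ports }S}y_S^\circ\ +\ o(1).
\end{equation}
Here, if $S$ is a side port of $K$,
\[
 y_S^\circ=y_i(B_S,\xi)-\sum_{\xi'\text{ extending }\xi|_{B_S}}y_i(B_S\cup K,\xi').
\]
This formula holds because $B_S\cup K$ is a member and a slot is filled at most once. Similarly, $\rho(C,\tau)$ equals, up to $o(1)$, the product of $\kappa(K_\tau)t^{\ell(K_\tau)}$ and the normalized numbers of open slots for $\tau$ at the other ports. Those numbers are linear in $y_i$. Hence \eqref{eq:drift} is a Lipschitz function of $y_i$ in the range considered.

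Now substitute $y(C,\xi)=t^{e(C)}x(C,\xi)$. By \eqref{eq:markov},
\begin{gather*}
 y_S^\circ=t^{e(B_S)}(1-s_{K,S})\,x(B_S,\xi),\\
 \rho(C,\tau)=\kappa(K)\,s_{K,C}\,x_\tau^{r(K)-1}\prod_{S\ne C}(1-s_{K,S})\qquad(K=K_\tau).
\end{gather*}
Therefore $b(C,\tau)=1-s_{K,C}$. All factors $\kappa(K)$ and $1-s_{K,S}$ in \eqref{eq:drift} cancel against \eqref{eq:w}, leaving $t^{e(C)-1}x(C,\xi)$. Summing over $e\in C$ gives the derivative of $t^{e(C)}x(C,\xi)$.

The increment $y_{i+1}-y_i$ is $1/M$ times the sum of \eqref{eq:drift} over $e\in C$, apart from the effect of discarded pairs. That effect requires a bounded cluster with two pairs active in the same round, so it is $O_{x,\delta}(M^{-2})$. The discrete Gr\"onwall inequality completes the induction for large $M$.
\end{proof}

\subsection{The cost of the process}

\begin{proof}[Proof of Proposition~\ref{prop:lower}]
We write $o_*(1)$ for a quantity that vanishes when $n\to\infty$, then $M\to\infty$, and then $\delta\to0$.

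Let $\mathbf D$ record the pairs drawn in each round, and let $\mathbf M$ record all marks chosen. Let $P_0$ be the law of $\mathbf D$ for $M$ independent copies of $G(n,p')$. By data processing,
\begin{equation}\label{eq:KL}
 \KL(G^*\,\|\,G(n,p))\le\E\log\frac{\Pr(\mathbf D,\mathbf M)}{P_0(\mathbf D)}+\mathsf H(\mathbf M\mid\mathbf D),
\end{equation}
where $\mathsf H$ is Shannon entropy. The first term on the right equals
\[
 \Lambda\Ent_0+\sum_{i<i_*}\sum_ep'\,\E\Bigl[\sum_\alpha g_e(\alpha)\log g_e(\alpha)+1-g_e\Bigr]+o(\Lambda).
\]
Expand $\log g_e(\alpha)=\sum_C\log z(C)$, and apply \eqref{eq:total}. By the proof of Lemma~\ref{lem:ode}, up to errors $O_{x,\delta}(1/M)+o(1)$, the pattern $(C,\xi)$ is created at normalized rate $e(C)t^{e(C)-1}x(C,\xi)$, and $b(S,\tau)=1-s_{K,S}$. So the sum is a Riemann sum for $\int_0^{1-\delta}(\Lambda\mathcal J+\Theta')$. Here \eqref{eq:meanfield} is used with $u_C=x(\chi(C))/\lambda(\chi(C))$ for rainbow $C$, and $u_C=0$ otherwise.

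By (P2) we have $u_C\le1$, so pieces that are not rainbow contribute $O(\Lambda/m)$ to $\Theta(1)$. By \eqref{eq:integral}, the first term in \eqref{eq:KL} is thus $\Lambda(\Ent(x)+O(1/m)+o_*(1))$.

For the second term, note that $\mathbf D$ determines the unmarked graph $G_{i_*}$, and that the marks of atoms determine all other marks. Predict the mark of each atom from its skeleton ball in $G_{i_*}$. By Lemma~\ref{lem:ode} and (P1), the expected number of offers not met by an adjacent piece is $o_*(1)\Lambda$. By Lemma~\ref{lem:valid}(b,c), so is the expected number of wrong predictions, including the marks chosen for discarded pairs. There are $O_x(\Lambda)$ marks in expectation, from a fixed finite set. Coding each mark relative to its prediction gives $\mathsf H(\mathbf M\mid\mathbf D)=o_*(1)\Lambda$.

It remains to count copies of $H$. Factorization and Lemma~\ref{lem:ode} give
\[
 \E N_H(G_{i_*})/\E N_H\le t(H,x)+O(1/m)+o_*(1).
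\]
Factorization for the disjoint union of two copies of $H$ shows that $N_H(G_{i_*})$ has variance $o(\mu(H)^2)$. Overlapping pairs of copies contribute only $O(\mu(H)^2(n^{-1}+\Lambda^{-1}))$.

Counting among the active pairs, the expected number of copies in $G^*$ that use a discarded pair is $O_{x,\delta}(\mu(H)/M)$. The remaining new copies use a pair from the last rounds. Their expected number is $O(\delta\mu(H))$, by factorization for the subgraphs of $H$ and (P2). Hence $\Pr(G^*\in\cL(\eta))=1-o_*(1)$ if $C_0$ is large. Data processing gives
\[
 \Pr(G^*\in\cL(\eta))\,D_n(\eta)\le\KL(G^*\,\|\,G(n,p))+\log2,
\]
and the proposition follows.
\end{proof}

\section{The rate function and its phase transitions}\label{sec:end}

\subsection{The general formula}

\begin{lemma}\label{lem:continuity}
The function $\bar d(\eta):=\limsup D_n(\eta)/\Lambda$ is right continuous on $[0,1)$.
\end{lemma}

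\begin{proof}
The function is nonincreasing. Let $\eta>0$, let $\varepsilon$ be small, and put $\delta=\varepsilon\eta/2$. Fix a leading subgraph $F$ with an edge. In each copy of $H$ in $K_n$, distinguish a vertex that lies in a copy of $F$ inside it. Let $V_0$ contain each vertex independently with probability $\varepsilon$.

For a graph in $\cL(\eta+\delta)$, Markov's inequality shows that with probability at least $\varepsilon/2$, at most $\eta\,\E N_H$ copies have their distinguished vertex outside $V_0$. So for some fixed $V_0$ of size at most $2\varepsilon n$, this decreasing event has probability at least $(\varepsilon/4)\Pr(\cL(\eta+\delta))$. If in addition no copy of $F$ touches $V_0$, then $\cL(\eta)$ holds. Harris's inequality gives $\bar d(\eta)\le\bar d(\eta+\delta)+O(\varepsilon)$.

For $\eta=0$, take $\delta$ from Lemma~\ref{lem:removal} and apply Proposition~\ref{prop:pin} to $\cL(\delta/2)$. By factorization, Lemma~\ref{lem:removal} applies to $u_B=p^{-e(B)}\Pr(B\subseteq G)$. Let $Z$ count the graphs of the resulting family $\cZ$ that are present, so that $Z=0$ implies $N_H=0$. After adding independent edges of probability $p$ on $W$, the graph $G$ has $\E Z=O(\varepsilon\Lambda)$. Put $\psi(s):=\E s^Z$, computed in $G(n,p)$. The Gibbs variational inequality gives
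\[
 \log\psi(\varepsilon)\ge-D_n(\delta/2)-O(\varepsilon\log(1/\varepsilon))\Lambda.
\]
Let $Y_B$ indicate the presence of $B$. By Harris's inequality,
\[
 \E[Y_Bs^{Z-Y_B}]\le p^{e(B)}\,\E s^{Z-Y_B},\qquad \psi(s)\ge(1-p^{e(B)})\,\E s^{Z-Y_B}.
\]
Summing over $B\in\cZ$ shows that $\psi'/\psi=O(\Lambda)$ on $(0,1]$. Hence $\log\Pr(Z=0)\ge\log\psi(\varepsilon)-O(\varepsilon\Lambda)$, and so $\bar d(0)\le\bar d(\delta/2)+O(\varepsilon\log(1/\varepsilon))$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For small $\delta>0$, Proposition~\ref{prop:lower} gives
\[
 \bar d(\eta+2\delta)\le\liminf_m\Phi_m(\eta+\delta)\le\Phi(\eta).
\]
Thus $\bar d(\eta)\le\Phi(\eta)$ by Lemma~\ref{lem:continuity}. Proposition~\ref{prop:upper} is the matching bound.
\end{proof}

\subsection{Generic densities}

\begin{proof}[Proof of Theorem~\ref{thm:generic}]
Every member is an atom, and every complex is a single member. A profile is therefore an array $u_F=x(F)/\lambda(F)\in[0,1]$ on the members in $K_m$, with cost $\sum_F\lambda(F)h(u_F)$.

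Such an array defines a system of step kernels, set to zero on boxes with a repeated color. This changes the cost and the $H$-density by $O(1/m)$. Conversely, the box averages of any kernel converge to it in $L^1$. So $\Phi(\eta)$ is the right limit at $\eta$ of the infimum in \eqref{eq:generic}. That infimum is right continuous. For $\eta>0$, multiply the kernels by a constant slightly below $1$. For $\eta=0$, apply Lemma~\ref{lem:removal} in $K_m$ and set $u=0$ on $\cZ$. In both cases the cost changes little, by uniform continuity of $h$. This proves \eqref{eq:generic}.

For (i), put $\eta=q^k$. Let $w=w_F$ be feasible, with mean $d$ and variance $\sigma^2$. If $d\le q$ then $\int h(w)\ge h(q)$ by Jensen's inequality. Suppose that $d>q$. On expanding $t(H,w)$ around $d$, the linear terms vanish and each higher term is at most $\sigma^2$ in absolute value. Hence $kq^{k-1}(d-q)\le2^k\sigma^2$. Since $h''\ge1$ on $(0,1]$,
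\[
 \int h(w)\ge h(q)-(d-q)\log(1/q)+\sigma^2/2,
\]
and this is at least $h(q)$ when $q$ is close to $1$.

On the other hand, if $\int h(w)<h(q)$ then $d>q$, and for $0<s<1$,
\[
 \int h(sw)-h(sq)=s\Bigl(\int h(w)-h(q)\Bigr)+(d-q)\,s\log s<0.
\]
So the set where $\Psi(\eta)<h(\eta^{1/k})$ is an initial interval of $(0,1)$. Let $\eta_c$ be its supremum, or $0$ if it is empty. Equality holds at $\eta_c$ by right continuity.

For (ii), replace a kernel with $t(H,w)=0$ by the indicator of the set where it is positive. This preserves the constraint and does not increase the cost.
\end{proof}

\subsection{A continuous transition}
Put $G(\varepsilon):=(1+\varepsilon)\log(1+\varepsilon)+(1-\varepsilon)\log(1-\varepsilon)$.

\begin{lemma}\label{lem:two}
Let $\varepsilon\in[0,1]$. If $a,b$ are bounded probability densities on $[0,1]$ with $\int ab\le1-\varepsilon^2$, then $\int a\log a+\int b\log b\ge G(\varepsilon)$.
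\end{lemma}

\begin{proof}
By continuity we may take $\varepsilon=\tanh\theta_0$ with $0<\theta_0<\infty$. Put $\nu=\theta_0\coth\theta_0$. We can then choose $\zeta$ so that $(1+\varepsilon,1-\varepsilon)$ is a critical point of
\[
 P(a,b)=a\log a+b\log b+\nu ab-\zeta(a+b).
\]
The minimum of $P$ on $[0,\infty)^2$ is attained in the interior. At a critical point $s(1+\tanh\theta,1-\tanh\theta)$ with $\theta>0$, the two equations become
\[
 \nu s=\theta\coth\theta,\qquad \log(\theta/\sinh\theta)+\theta\coth\theta=\zeta-1+\log\nu.
\]
The left side of the second equation tends to $1$ at $0$ and has derivative $1/\theta-\theta/\sinh^2\theta>0$. So $\theta=\theta_0$ and $s=1$. A critical point $(s,s)$ has $\log(\nu s)+\nu s=\zeta-1+\log\nu>1$. Then $\nu s>1$, and the point is a saddle. Thus $P\ge P(1+\varepsilon,1-\varepsilon)$ everywhere, and integrating proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:example}]
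Subgraphs of $F_0$ on $2,3,4,5,6$ vertices have at most $1,3,6,9,12$ edges. For $p\ll n^{-4/11}$, every proper subgraph with an edge therefore has $\mu\gg\mu(F_0)=n^6p^{12}$. A subgraph of $H_0$ with edges in both copies has $\mu\ge\mu(F_0)^2/n\gg\mu(F_0)$, because $p\gg n^{-5/12}$. So $p$ is generic, and the leading subgraphs are the two copies of $F_0$.

Let a kernel $w$ have mean $d>0$, and let $da$ and $db$ be its marginals in coordinates $1$ and $6$. Then $t(H_0,w)=d^2\int ab$, and superadditivity of relative entropy gives
\[
 \int h(w)\ge h(d)+d\Bigl(\int a\log a+\int b\log b\Bigr).
\]
Equality holds here and in Lemma~\ref{lem:two} for $w=d(1+\varepsilon\varsigma(y_1))(1-\varepsilon\varsigma(y_6))$, where $\varsigma=\pm1$ on the two halves of $[0,1]$. This kernel is invariant, since $1$ and $6$ are the only vertices of degrees $3$ and $5$. Truncating it at $1$ increases neither its cost nor its $H_0$-density. Consequently
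\[
 \Psi(q^2)=\min\bigl\{h(d)+d\,G(\varepsilon):\ d\ge0,\ 0\le\varepsilon\le1,\ d^2(1-\varepsilon^2)\le q^2\bigr\}.
\]
For $q=0$ the minimum is $3/4$, attained at $\varepsilon=1$ and $d=1/4$.

For $0<q<1$ the constraint is active, since the only unconstrained local minimum is $(d,\varepsilon)=(1,0)$. Write $\varepsilon=\tanh\theta$ and $d=q\cosh\theta$. The cost becomes
\[
 Q(\theta)=1+q\bigl[2\theta\sinh\theta-\cosh\theta\,(1+\log\cosh\theta-\log q)\bigr],
\]
and
\[
 Q'(\theta)=q\sinh\theta\,\bigl(L(\theta)-\log(1/q)\bigr),\qquad L(\theta):=2\theta\coth\theta-\log\cosh\theta.
\]
We have $L'(\theta)\sinh^2\theta=\sinh\theta\cosh\theta+\tanh\theta-2\theta$. This vanishes at $0$ and has derivative $\cosh2\theta+\cosh^{-2}\theta-2>0$. Thus $L$ increases from $2$ to $\infty$. The minimum of $Q$ is at $\theta=0$ if $q\ge e^{-2}$, and at the solution of $L(\theta)=\log(1/q)$ otherwise. Substitution gives the stated formula.

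For $q<e^{-2}$ we obtain $\frac d{dq}\Psi(q^2)=-2\theta/\sinh\theta$. As $q\uparrow e^{-2}$ this tends to $-2=h'(e^{-2})$. Finally, $L(\theta)=2+\theta^2/6+O(\theta^4)$ and $-2\theta/\sinh\theta=-2+\theta^2/3+O(\theta^4)$. The second derivative of $\Psi(q^2)$ at $q=e^{-2}$ is therefore $-2e^2$ from the left, while it is $h''(e^{-2})=e^2$ from the right.
\end{proof}

\end{document}
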